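# Large symmetric subsets of convex bodies, and the Brunn–Minkowski inequality for convolution bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^n$ be a convex body with centroid at the origin. The classical bound $|K\cap(-K)|\ge 2^{-n}|K|$ has only recently been improved by a small exponential factor, and the conjectured optimal base is $2/e$. We obtain the base $16/27$ by an elementary argument, and the base $2/\pi$ using the recent sharp bound for the isotropic constant. We also determine the best constant in the Brunn–Minkowski inequality for $\theta$-convolution bodies, up to a factor $1+O(1/n)$ in volume, uniformly in $\theta$. Balls and simplices exchange roles at $\theta^{1/n}\approx3/5$.

## 1. Introduction

For convex bodies $K,L\subset\mathbb R^n$, consider the function $1_K*1_L(x)=|K\cap(x-L)|$. Following Alonso-Gutiérrez, Jiménez and Villa [1], put
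$$M(K,L)=\max_x|K\cap(x-L)|,\qquad K+_\theta L=\{x\in K+L:\ |K\cap(x-L)|\ge\theta M(K,L)\}.$$
We prove lower bounds for the maximum $M(K,L)$ and for the volume of the convolution bodies $K+_\theta L$.

### 1.1. The largest symmetric subset

The ratio $\Delta(K)=M(K,K)/|K|$ is the relative volume of the largest centrally symmetric subset of $K$. It is called the Kovner–Besicovitch measure of symmetry. A conjecture going back to Fáry and Rédei [5] (see [7]) says that simplices minimize it. For a simplex, $\Delta^{1/n}\to2/e=0.735\ldots$

The previously known general bounds are as follows.

- Stein [15] proved $\Delta(K)\ge2^{-n}$ in 1956. Milman and Pajor [12] proved $|K\cap(-K)|\ge2^{-n}|K|$ when the centroid is at the origin.
- Huang, Slomka, Tkocz and Vritsiou [8] gained a factor $e^{c\sqrt n}$, using thin-shell estimates.
- Campos, van Hintum, Morris and Tiba [4] proved $\Delta(K)\ge2^{-n}\exp\big(n/(2^{15}L_K^2)\big)$, and a similar bound at the centroid.

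Here $L_K=(\det\operatorname{Cov}K)^{1/2n}|K|^{-1/n}$ is the isotropic constant. Klartag and Lehec [10] showed that it is bounded, so the gain in [4] is exponential. A recent preprint of OpenAI [13] proves that simplices maximize $L_K$, whence $L_K<1/e$. Kipp and Milman [9] give a short proof that $L_K<0.485$.

Substituting $L_K\le1/e$ in [4] gives the base $0.5001\ldots$. Optimizing the constants in that argument raises it to about $0.548$.

**Theorem 1.** *Let $K\subset\mathbb R^n$ be a convex body with centroid at the origin. Then*
$$\text{(a)}\quad\frac{|K\cap(-K)|}{|K|}\ge\Big(\frac{16}{27}\Big)^n,\qquad\qquad\text{(b)}\quad\frac{|K\cap(-K)|}{|K|}\ge\Big(\frac{0.0388}{L_K}\Big)^{n/5}.$$
*In particular, the bound $L_K<1/e$ of [13] gives*
$$|K\cap(-K)|\ \ge\ \Big(\frac2\pi\Big)^n|K|.$$

Here $16/27=0.592\ldots$ and $2/\pi=0.636\ldots$. Part (a) uses only the Brunn–Minkowski and Jensen inequalities. Part (b) also uses the sharp Young inequality and one estimate from [9]. Without [13], part (b) and the bound $L_K<0.485$ give the base $3/5$. We do not reach the conjectured base $2/e$.

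The main new tool is a sharp pointwise bound for $1_K*1_K*1_K$ by the square of $1_K*1_K$ (Lemma 4). A second, independent argument gives the base $16/27$ for pairs of bodies.

**Theorem 2.** *For all convex bodies $K,L\subset\mathbb R^n$,*
$$M(K,L)\ \ge\ \binom{2n}n\binom{3n}n^{-1}M(K,-L).$$
*In particular, $\Delta(K)\ge\binom{2n}n/\binom{3n}n\sim\frac2{\sqrt3}\big(\frac{16}{27}\big)^n$.*

### 1.2. The Brunn–Minkowski problem for convolution bodies

The problem posed in [1] is to find
$$\varphi_n(\theta)=\inf_{K,L}\frac{|K+_\theta L|}{(|K|^{1/n}+|L|^{1/n})^n},\qquad 0\le\theta\le1 .$$
If $K=-L$ is a simplex, then by [14] the ratio equals
$$\sigma_n(\theta)=2^{-n}\binom{2n}n(1-\theta^{1/n})^n .$$
If $K=L$ is a ball, it equals $\beta_n(\theta)=R^n$, where $R\in[0,1]$ is defined by
$$2\omega_{n-1}\int_R^1(1-x^2)^{(n-1)/2}\,dx=\theta\,\omega_n \tag{1}$$
and $\omega_n$ is the volume of the Euclidean unit ball $B$.

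It was shown in [1] that $\varphi_n(\theta)\ge(1-\theta^{1/n})^n$, and it was observed there that the best example seems to depend on $\theta$. Alonso-Gutiérrez and Martín Goñi [2] proved that $\varphi_n=\sigma_n$ for $\theta\ge(3/4)^n$; see also the recent improvement [3]. We show that the two examples above account for the whole range of $\theta$.

**Theorem 3.** *There is an absolute constant $C$ such that, for all $n$ and all $\theta\in[0,1]$,*
$$\min\Big\{\sigma_n(\theta),\ \Big(1-\frac Cn\Big)\beta_n(\theta)\Big\}\ \le\ \varphi_n(\theta)\ \le\ \min\{\sigma_n(\theta),\beta_n(\theta)\}.$$
*Consequently,*
$$\lim_{n\to\infty}\varphi_n(t^n)^{1/n}=\begin{cases}\sqrt{1-t^2},&0\le t\le3/5,\\ 2(1-t),&3/5\le t\le1.\end{cases}$$

Thus, for fixed $t>3/5$ and large $n$, simplices are exactly extremal at $\theta=t^n$. For fixed $t<3/5$ they are not, and balls are extremal up to a factor $1+O(1/n)$ in volume. To my knowledge, neither the ball regime nor the location of the transition was known.

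## 2. Convolution powers of a convex body

Fix a convex body $K$, and let $F_m=1_K*\dots*1_K$ with $m\ge2$ factors. Then $F_m(x)$ is the volume of
$$\{(a_1,\dots,a_{m-1})\in K^{m-1}:\ x-a_1-\dots-a_{m-1}\in K\}.$$
By the Brunn–Minkowski inequality, $F_m$ is log-concave, and every compact convex set $Q\subset\mathbb R^n$ satisfies
$$|Q|\le2^{-n}|Q-Q|. \tag{2}$$
If $Q$ is empty, so is $Q-Q$.

**Lemma 4.** *For every $x\in\mathbb R^n$,*
$$F_3(3x)\le\Big(\frac98\Big)^nF_2(2x)^2, \tag{3}$$
$$F_4(4x)\le\Big(\frac8{3\sqrt3}\Big)^nF_2(2x)^3. \tag{4}$$

Equality holds in (3) for $K=[-1,2]^n$ and $x=0$.

*Proof.* Replacing $K$ by $K-x$, we may assume $x=0$. Put $P=K\cap(-K)$, so that $F_2(0)=|P|$.

*Proof of (3).* Parametrize triples with sum zero as $(b,\,-b/2+u,\,-b/2-u)$. The map from $(b,u)$ to the first two entries has Jacobian $1$. Let
$$Q_u=\{b\in K:\ -b/2+u\in K,\ -b/2-u\in K\}.$$
This set is compact and convex. By (2),
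$$F_3(0)=\int|Q_u|\,du\le2^{-n}|\Omega|,\qquad \Omega=\{(d,u):\ d\in Q_u-Q_u\}\subset\mathbb R^{2n}.$$
The set $\Omega$ is compact. Let $(d,u)\in\Omega$, and write $d=b-b'$ with $b,b'\in Q_u$. By convexity,
$$\frac{d\pm2u}3=\frac13\,b+\frac23\Big(-\frac{b'}2\pm u\Big)\in K .$$
Exchanging $b$ and $b'$ shows that $(-d\pm2u)/3\in K$ as well. Hence the linear map
$$(d,u)\mapsto\Big(\frac{d+2u}3,\ \frac{d-2u}3\Big)$$
sends $\Omega$ into $P\times P$. Its Jacobian is $(4/9)^n$, so $|\Omega|\le(9/4)^n|P|^2$. This proves (3).

*Proof of (4).* Parametrize quadruples with sum zero as $(b+u,\,b-u,\,-b+w,\,-b-w)$. The map from $(b,u,w)$ to the first three entries has Jacobian $2^n$. Let $Q_{u,w}$ be the compact convex set of those $b$ for which all four entries lie in $K$. By (2),
$$F_4(0)=2^n\iint|Q_{u,w}|\,du\,dw\le|\Omega'|,\qquad\Omega'=\{(d,u,w):\ d\in Q_{u,w}-Q_{u,w}\}.$$
If $d=b-b'$ with $b,b'\in Q_{u,w}$, then for all choices of signs
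$$\frac{d\pm u\pm w}2=\frac12(b\pm u)+\frac12(-b'\pm w)\in K .$$
The same holds with $-d$ in place of $d$. So the four points
$$p_1=\tfrac{d+u+w}2,\quad p_2=\tfrac{d-u-w}2,\quad p_3=\tfrac{-d+u-w}2,\quad p_4=\tfrac{-d-u+w}2$$
lie in $P$, and their sum is zero. The map $(d,u,w)\mapsto(p_1,p_2,p_3)$ has Jacobian $2^{-n}$. Since $P=-P$, we obtain
$$|\Omega'|\le2^n\,(1_P*1_P*1_P*1_P)(0)=2^n\|1_P*1_P\|_2^2 .$$
The sharp Young inequality of Beckner and Brascamp–Lieb [11, Theorem 4.2] gives
$$\|f*g\|_2\le(2\cdot3^{-3/4})^n\|f\|_{4/3}\|g\|_{4/3}.$$
Thus $\|1_P*1_P\|_2^2\le\big(4/(3\sqrt3)\big)^n|P|^3$, and (4) follows. ∎

**Lemma 5.** *For every integer $k\ge2$,*
$$F_{3k}(0)\le\Big(\frac23\Big)^n\Big(\frac{27}{16}\Big)^{nk}F_2(0)^k\,F_{2k}(0). \tag{5}$$
*Moreover,*
$$F_6(0)\le\Big(\frac{27\sqrt3}{16}\Big)^nF_2(0)^5. \tag{6}$$

*Proof.* We integrate over $z_1,\dots,z_{k-1}\in\mathbb R^n$, with $z_k=-(z_1+\dots+z_{k-1})$. The function $F_{3k}$ is the $k$-fold convolution of $F_3$. A change of scale and (3) give
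$$F_{3k}(0)=\Big(\frac32\Big)^{n(k-1)}\int\prod_{j=1}^kF_3\Big(\frac{3z_j}2\Big)\le\Big(\frac32\Big)^{n(k-1)}\Big(\frac98\Big)^{nk}\int\prod_{j=1}^kF_2(z_j)^2 .$$
By log-concavity, $\prod_jF_2(z_j)\le F_2(0)^k$. Also $\int\prod_jF_2(z_j)=F_{2k}(0)$. This proves (5).

Taking $k=2$ and applying (4) gives (6), because $\frac{243}{128}\cdot\frac8{3\sqrt3}=\frac{27\sqrt3}{16}$. ∎

## 3. Proof of Theorem 1

We compare Lemma 5 with lower bounds for $F_m(0)$. The idea of estimating a higher convolution power from both sides comes from [4], where the upper bound uses log-concavity alone.

Let $K$ have centroid $0$. Write $p_m=F_m/|K|^m$ for the density of a sum of $m$ independent uniform points of $K$. We denote differential entropy by $h$ and relative entropy by $D(\cdot\,\|\,\cdot)$.

### Part (a)

Let $S$ have density $p_m$. It has mean zero and takes values in $mK$. Since $\log p_m$ is concave, Jensen's inequality gives
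$$\log p_m(0)\ge\mathbb E\log p_m(S)=-h(S)\ge-\log|mK| .$$
Together with the trivial upper bound, this yields
$$m^{-n}|K|^{m-1}\le F_m(0)\le|K|^{m-1}.$$
So $F_m(0)^{1/m}\to|K|$. Take $k$-th roots in (5) and let $k\to\infty$. We get
$$|K|^3\le\Big(\frac{27}{16}\Big)^n|K\cap(-K)|\,|K|^2,$$
which is (a). ∎

### Part (b)

We use the following result of Kipp and Milman [9, Lemma 2.1 and §4.2]. Throughout, $G$ is a standard Gaussian vector in $\mathbb R^n$.

> Let $Y$ have mean zero and density $e^{-V}$, where $V$ is smooth and $\alpha I\preceq\nabla^2V\preceq\beta I$ for some $0<\alpha\le\beta<\infty$. Then there is a symmetric positive definite matrix $A$ such that the Brenier map $T$ from $G$ to $AY$ satisfies $\mathbb E[T(G)\otimes G]=I$ and $\mathbb E|T(G)|^2\le5n/4$.

**Lemma 6.** *Let $X$ be a log-concave random vector with mean zero and covariance $I$. There is a coupling of $X$ and $G$ such that $\|\mathbb E[X\otimes G]\|_{HS}^2\ge4n/5$.*

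*Proof.* Suppose first that $X$ satisfies the regularity assumption above, and realize it as $X=A^{-1}T(G)$. Then $\mathbb E[X\otimes G]=A^{-1}$ and $\operatorname{tr}A^2=\mathbb E|AX|^2\le5n/4$. By Cauchy–Schwarz,
$$\operatorname{tr}A^{-2}\ge \frac{n^2}{\operatorname{tr}A^2}\ge\frac{4n}5.$$

A general $X$ is a weak limit of such vectors $X_j$ with mean zero and covariance $I$. To construct them, convolve the density with a Gaussian of covariance $\delta I$, multiply by $e^{-\delta|x|^2/2}$, and renormalize the mass, mean and covariance; see [9, Appendix A.2]. The couplings $(X_j,G)$ are tight, so a subsequence converges weakly to a coupling of $X$ and $G$. By Hölder's inequality, the products $|X_j||G|$ are bounded in $L^{4/3}$. Hence $\mathbb E[X_j\otimes G]\to\mathbb E[X\otimes G]$ along this subsequence. ∎

Statement (b) is invariant under linear maps. So we may assume that the uniform vector $X$ on $K$ has covariance $I$, and then $|K|=L_K^{-n}$. We bound $p_6(0)$ from below by constructing six negatively correlated uniform points of $K$.

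Let $r=1/10$. Let $G_1,\dots,G_6$ be jointly Gaussian, each standard in $\mathbb R^n$, with $\mathbb E[G_i\otimes G_j]=-rI$ for $i\ne j$. The underlying $6\times6$ correlation matrix has eigenvalues $1+r$ (five times) and $1-5r$. It is therefore positive definite, with determinant
$$\delta_0=(1.1)^5/2=0.805255 .$$
Given the $G_i$, sample $X_1,\dots,X_6$ independently, drawing $X_i$ from the conditional law of $X$ given $G=G_i$ in Lemma 6. Each $X_i$ is uniform on $K$. Put $S=X_1+\dots+X_6$.

*The variance of $S$.* Expand $U(g)=\mathbb E[X\mid G=g]$ into Hermite components, $U=\sum_{k\ge1}U_k$, and put $e_k=\mathbb E|U_k(G)|^2$. Then $\sum_ke_k\le n$ and $e_1=\|\mathbb E[X\otimes G]\|_{HS}^2\ge4n/5$. For $i\neq j$, Mehler's formula gives
$$\mathbb E\langle X_i,X_j\rangle=\sum_{k\ge1}(-r)^ke_k\le-re_1+r^2(n-e_1)\le-0.078\,n .$$
Hence $\mathbb E|S|^2\le(6-30\cdot0.078)\,n=3.66\,n$. Gaussians maximize entropy for a given second moment, so
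$$h(S)\le\frac n2\log(2\pi e\cdot3.66). \tag{7}$$

*The relative entropy of $S$.* The relative entropy of $(G_1,\dots,G_6)$ with respect to six independent standard Gaussians is $-\frac n2\log\delta_0$. Applied to independent Gaussians, our sampling procedure produces a sum with density $p_6$. The data processing inequality therefore gives
$$-\frac n2\log\delta_0\ \ge\ D(S\,\|\,p_6)=-h(S)-\mathbb E\log p_6(S)\ \ge\ -h(S)-\log p_6(0).$$
The last step is Jensen's inequality, using $\mathbb ES=0$. With (7), we obtain
$$F_6(0)=|K|^6p_6(0)\ge|K|^5L_K^{-n}\Big(\frac{\delta_0}{2\pi e\cdot3.66}\Big)^{n/2}.$$

Comparing this with (6) yields
$$\Big(\frac{|K\cap(-K)|}{|K|}\Big)^5\ge\Big(\frac{c_0}{L_K}\Big)^n,\qquad c_0=\frac{16}{27\sqrt3}\Big(\frac{0.805255}{2\pi e\cdot3.66}\Big)^{1/2}=0.03883\ldots$$
This proves (b). The two stated consequences follow from
$$0.0388\,e>0.105>(2/\pi)^5,\qquad 0.0388/0.485=0.08>(3/5)^5.\qquad∎$$

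## 4. Proof of Theorem 2

The function $(1_K*1_L)^{1/n}$ is concave on $K+L$. Together with the Brunn–Minkowski inequality, this gives the following fact (see [1, Proposition 2.2]):
$$t\mapsto|K+_{t^n}L|^{1/n}\ \text{ is concave and nonincreasing on }[0,1]. \tag{8}$$

Apply this to the pair $(K,-L)$. Put
$$F=1_K*1_{-L},\quad M'=M(K,-L),\quad V(\theta)=|K+_\theta(-L)|,\quad w(\theta)=(1-\theta^{1/n})^n.$$
By (8), the ratio $V/w$ is nondecreasing on $[0,1)$. The layer-cake formula gives
$$|K||L|=\int F=M'\int_0^1V\,d\theta,\qquad\int F^2=M'^2\int_0^12\theta V\,d\theta .$$
By Chebyshev's inequality for two nondecreasing functions, applied with the measure $w\,d\theta$,
$$\frac{\int F^2}{M'|K||L|}=\frac{\int_0^12\theta V\,d\theta}{\int_0^1V\,d\theta}\ \ge\ \frac{\int_0^12\theta w\,d\theta}{\int_0^1w\,d\theta}=\binom{2n}n\binom{3n}n^{-1}.$$

On the other hand, $|\widehat{1_{-L}}|=|\widehat{1_L}|$. So Plancherel's theorem gives
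$$\int F^2=\int(1_K*1_L)^2\le M(K,L)\,|K||L| .$$
The two estimates prove the first claim. For the second, note that $M(K,-K)=|K|$. ∎

The invariance of $\|1_K*1_L\|_2$ under reflection of $L$ is standard in additive combinatorics. Gorodzha [6] recently used the same symmetry in Hadwiger's covering problem.

## 5. Proof of Theorem 3

The upper bound is given by the two examples. For the lower bound we may assume that $n$ exceeds a large absolute constant, since the remaining cases are covered by enlarging $C$.

Fix $K$ and $L$, and define
$$\rho(t)=\frac{|K+_{t^n}L|^{1/n}}{|K|^{1/n}+|L|^{1/n}},\qquad R(t)=\beta_n(t^n)^{1/n},\qquad c=\frac12\binom{2n}n^{1/n}.$$
We must show that
$$\rho(t)^n\ge\min\{c^n(1-t)^n,\ (1-C/n)R(t)^n\},\qquad 0\le t\le 1. \tag{9}$$
For $t=0$ this follows from the Brunn–Minkowski inequality. By (8), $\rho$ is concave and nonincreasing, and it is positive on $[0,1)$.

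### Step 1. Balls are extremal on average

We claim that
$$\int_0^u(s\rho(s))^n\,\frac{ds}s\ \ge\ \int_0^u(sR(s))^n\,\frac{ds}s\qquad(0<u\le1). \tag{10}$$

By symmetry and scaling, assume $|L|=\omega_n$ and $|K|=a^n\omega_n$ with $a\ge1$. Put $F=1_K*1_L$, $F^*=1_{aB}*1_B$ and $M=M(K,L)\le\omega_n$.

The Riesz rearrangement inequality [11, Theorem 3.7] says that $\int_EF\le\int_{E^*}F^*$, where $E^*$ is the centered ball with $|E^*|=|E|$. Taking $E=\{F>\tau\}$ gives $\int(F-\tau)_+\le\int(F^*-\tau)_+$ for every $\tau>0$. Since $\int F=\int F^*$, it follows that $\int\min(F,\tau)\ge\int\min(F^*,\tau)$. Therefore
$$\int_0^\theta|K+_\eta L|\,d\eta=\int\min\Big(\frac FM,\theta\Big)\ge\int\min\Big(\frac{F^*}M,\theta\Big)\ge\int\min\Big(\frac{F^*}{\omega_n},\theta\Big)=\int_0^\theta|aB+_\eta B|\,d\eta .$$

If $|y|\le1$, then $(a+1)y+aB\supset2y+B$, so $F^*((a+1)y)\ge|B\cap(2y+B)|$. This shows that
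$$|aB+_\eta B|\ge(a+1)^n\omega_n\beta_n(\eta).$$
Substituting $\eta=s^n$ and $\theta=u^n$ proves (10).

We also record that
$$n\int_0^1(s\rho(s))^n\,\frac{ds}s=\frac{|K||L|}{M\,(a+1)^n\omega_n}\ge2^{-n}. \tag{11}$$

### Step 2. The profile of the ball

Taking $n$-th roots in (1) and using monotonicity shows that $R(t)\to\sqrt{1-t^2}$ as $n\to\infty$, for each fixed $t$.

Let $\kappa(t)=-tR'(t)/R(t)$. Differentiate (1) with $\theta=t^n$, and substitute $1-x^2=(1-R^2)v^2$. This gives
$$\kappa=\frac{1-R^2}R\int_0^1\frac{n\,v^n\,dv}{\sqrt{1-(1-R^2)v^2}} .$$
The square root is at least $R$, so $0\le\kappa\le(1-R^2)/R^2$. For $R\in[1/2,1]$, the formula also bounds $|d\kappa/dR|$ by an absolute constant. Finally, $dR/d\log t=-R\kappa$.

Now $R(2/3)\to\sqrt5/3$, $R(3/4)\to\sqrt7/4>1/2$ and $R(3/5)\to4/5$. So for all large $n$, with an absolute constant $C_1$,
$$\kappa\le0.9\ \text{ on }(0,\tfrac23],\qquad\Big|\frac{d\kappa}{d\log t}\Big|\le C_1\ \text{ on }(0,\tfrac34],\qquad\tfrac35R(\tfrac35)\le0.485,\qquad1.99\le c\le2. \tag{12}$$

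### Step 3. A bound on the slope of $\rho$

Fix $t\in(0,2/3]$. In proving (9) at $t$, we may assume that
$$\rho(t)<\min\{c(1-t),\,R(t)\}. \tag{13}$$
By concavity and monotonicity, there is $k\ge0$ such that
$$\rho(s)\le\rho(t)\big(1+k(1-s/t)\big)\qquad(0\le s\le1). \tag{14}$$
Taking $s=1$ shows that $k\le t/(1-t)$. We claim that $k\le4/5$.

Assume $k>0$. The right side of (14) equals $\rho(t)(1+k)(1-s/s_0)$, where $s_0=t(1+k)/k\ge1$. Insert this in (11) and extend the integral to $[0,s_0]$. Since $n\int_0^1v^{n-1}(1-v)^n\,dv=\binom{2n}n^{-1}$, we obtain
$$t\rho(t)\,\frac{(1+k)^2}k\ge c. \tag{15}$$
The function $(1+k)^2/k$ decreases on $(0,1]$ and increases on $[1,\infty)$.

If $1\le k\le t/(1-t)$, then $(1+k)^2/k\le1/(t(1-t))$. So (15) gives $\rho(t)\ge c(1-t)$, contrary to (13). Thus $k<1$.

Next, $t\rho(t)\le0.485$. For $t\le3/5$ this follows from (12) and (13), because $sR(s)$ is increasing where $\kappa<1$. For $t\ge3/5$ it follows from $ct(1-t)\le0.48$.

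Hence (15) gives $(1+k)^2/k\ge1.99/0.485>4.1$. The value of this function at $k=4/5$ is $4.05$, so $k\le4/5$, as claimed.

### Step 4. From the average to a pointwise bound

Keep $t$ and $k$ as in Step 3, and write $\kappa=\kappa(t)$. Set
$$y_0=\frac1{1-k}\in[1,5],\qquad u=te^{y_0/n}.$$
For large $n$ we have $u\le3/4$. Write $s=te^{y/n}$ with $y\le y_0$. Since $1+k(1-e^z)\le1-kz\le e^{-kz}$, inequality (14) gives
$$(s\rho(s))^n\le(t\rho(t))^n\,e^{(1-k)y}.$$
Taylor's formula for $\log R$ as a function of $\log s$, together with (12), gives
$$(sR(s))^n\ge(tR(t))^n\,e^{(1-\kappa)y}\Big(1-\frac{C_1y^2}{2n}\Big).$$

Insert both estimates in (10) and integrate over $y\in(-\infty,y_0]$. Since $1-\kappa\in[0.1,1]$ and $y_0\in[1,5]$, there is an absolute constant $C$ such that
$$\rho(t)^n\,\frac{e^{(1-k)y_0}}{1-k}\ \ge\ \Big(1-\frac Cn\Big)R(t)^n\,\frac{e^{(1-\kappa)y_0}}{1-\kappa}.$$
With $q=(1-\kappa)/(1-k)>0$, this reads
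$$\rho(t)^n\ge\Big(1-\frac Cn\Big)\frac{e^{q-1}}q\,R(t)^n .$$
Since $e^{q-1}\ge q$, we have proved (9) for $t\le2/3$.

### Step 5. The range $t\ge2/3$

We have $R(2/3)\to\sqrt5/3>2/3\ge c/3$. So for large $n$, inequality (9) at $t=2/3$ says that $\rho(2/3)\ge c/3$. As $\rho$ is concave and $\rho(1)\ge0$, it follows that $\rho(t)\ge c(1-t)$ on $[2/3,1]$. This completes the proof of (9).

The limit in Theorem 3 follows from $c\to2$ and $R(t)\to\sqrt{1-t^2}$. ∎
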